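\documentclass[12pt]{amsart}
\usepackage{geometry,amssymb,amsmath,amsthm,stmaryrd}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ep}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[Compactly supported eigenfunctions and unique continuation]{Compactly supported eigenfunctions and the failure of unique continuation for homogeneous fully nonlinear elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Uniformly elliptic, positively homogeneous operators $F(D^2u)$ behave much like linear ones at the bottom of the spectrum. We show that they need have neither a discrete spectrum nor the unique continuation property. In every dimension $n\geq 17$ we construct a Bellman operator with constant coefficients, arbitrarily close to the Laplacian, which has a smooth eigenfunction of compact support. In every domain, all large real numbers are eigenvalues of this operator. The example gives a negative answer to the question of unique continuation for Bellman--Isaacs equations, left open by Armstrong and Silvestre. We also prove that unique continuation fails for Pucci's operators with a bounded potential, in high dimensions and for every ellipticity ratio $\Gamma/\gamma>1$ sufficiently close to one.
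\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the eigenvalue problem
\begin{equation}\label{eq:EV}
\left\{\begin{aligned}
F(D^2u)&=\lambda u &&\text{in }\Omega,\\
u&=0&&\text{on }\partial\Omega,
\end{aligned}\right.
\end{equation}
where $\Omega\subseteq\R^n$ is a bounded domain and $F$ is uniformly elliptic and positively homogeneous of degree one. The main examples are the Bellman and Isaacs operators with constant coefficients, and among them the extremal operators of Pucci. When $F$ is linear, the eigenvalues form a discrete set, and a solution which vanishes on an open set vanishes identically. We ask whether these two facts survive for nonlinear $F$.

\medskip

The bottom of the spectrum is well understood. There are two principal half-eigenvalues, which govern the maximum and minimum principles; see Lions \cite{Lions}, Busca, Esteban and Quaas \cite{BEQ}, Quaas and Sirakov \cite{QS}, and the references in \cite{A}. Armstrong \cite{A} proved, for general homogeneous $F$, that they are followed by an interval free of eigenvalues, in which the inhomogeneous Dirichlet problem is solvable. Beyond this interval, a description of the spectrum is available for radial solutions, whose eigenvalues form two sequences tending to infinity \cite{BEQ,EFQ,II}.

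Unique continuation for fully nonlinear equations was proved by Armstrong and Silvestre \cite{AS} when $F$ is $C^{1,1}$ near the origin. Their theorem has been extended to operators depending on $x$ \cite{Ban} and to parabolic equations \cite{BG}. However, a homogeneous operator which is differentiable at the origin is linear. Accordingly, the question was left open in \cite{AS} for equations of Bellman--Isaacs type, even for those of Pucci. Partial results can be found in \cite{MNS}.

\medskip

In this paper we show that both facts can fail, even for convex operators which are as close to the Laplacian as we please. We construct a Bellman operator $F(D^2u)$ with an eigenfunction in $C_c^\infty(\R^n)$. By scaling, the set of eigenvalues of \eqref{eq:EV} then contains a half-line, whatever the domain. We next show that the failure of unique continuation is not confined to operators built for the purpose: Pucci's equation with a bounded potential has nontrivial solutions which vanish on a half-space. Both results require high dimension, and the second requires an ellipticity ratio close to one. We do not settle the case of Pucci's equation with zero potential.

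\medskip

For linear equations in dimension $n\geq3$ with H\"older continuous leading coefficients, counterexamples to unique continuation go back to Pli\'s \cite{Plis} and Miller \cite{Miller}, and Filonov \cite{Fil} found a compactly supported eigenfunction. See also \cite{Mesh,KLP}. From these works we take the idea of a solution which passes through infinitely many increasing frequencies in a finite distance. In the linear counterexamples this passage is driven by rough leading coefficients. Our leading terms do not depend on $x$, so it must be driven by the nonlinearity. The strategy of choosing a function first, and reading off an operator from the set of its Hessians, is that of Nadirashvili and Vl\u{a}du\c{t} \cite{NV}. For Pucci's equation we use instead a center manifold reduction in the manner of Kirchg\"assner \cite{Kir} and Mielke \cite{Mie}, and a maximum principle for narrow sets of the type introduced in \cite{BNV,Cabre}.

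\medskip

The results are stated in Section~\ref{sec:results}. The eigenfunction is constructed in Section~\ref{sec:bellman}. In Section~\ref{sec:entire} we find entire solutions of Pucci's equation whose rate of decay increases, and in Section~\ref{sec:glue} we join them together. Appendix~\ref{app} contains an explicit computation needed in Section~\ref{sec:entire}.

\section{Statements of main results}\label{sec:results}

We follow the conventions of \cite{A}, so that $-\Delta$ is elliptic. Let $\Sy^n$ be the space of symmetric $n$-by-$n$ matrices, with inner product $A:M=\trace(AM)$ and norm $|M|$. For $0<\gamma<\Gamma$, let $\llbracket\gamma,\Gamma\rrbracket\subseteq\Sy^n$ be the set of matrices with all eigenvalues in $[\gamma,\Gamma]$. By a \emph{Bellman operator with constants $\gamma,\Gamma$} we mean a function
\[
F(M)=\max_{A\in\mathcal A}\,[-\trace(AM)],
\]
where $\mathcal A\subseteq\llbracket\gamma,\Gamma\rrbracket$ is compact and nonempty. Such an operator is convex, uniformly elliptic and positively homogeneous. The choice $\mathcal A=\llbracket\gamma,\Gamma\rrbracket$ gives Pucci's operator $\mathcal P^+_{\gamma,\Gamma}$, and $\mathcal P^-_{\gamma,\Gamma}(M)=-\mathcal P^+_{\gamma,\Gamma}(-M)$.

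\begin{thm}\label{thm:bellman}
Let $n\geq17$ and $0<\gamma<\Gamma$. There exist a Bellman operator $F$ with constants $\gamma,\Gamma$, of class $C^\infty$ on $\Sy^n\setminus\{0\}$, and a nonzero function $\varphi\in C_c^\infty(\R^n)$ such that
\[
F(D^2\varphi)=\varphi\quad\text{in }\R^n.
\]
\end{thm}

\begin{cor}\label{cor:spectrum}
Let $F$ be as in Theorem~\ref{thm:bellman}. There is a constant $\lambda_0$ such that, if $\Omega$ contains a ball of radius $R$, then every $\lambda\geq\lambda_0R^{-2}$ is an eigenvalue of \eqref{eq:EV}, with an eigenfunction in $C_c^\infty(\Omega)$.
\end{cor}

Indeed, if $x_0$ is the center of the ball, we may take $\varphi(\sqrt\lambda\,(x-x_0))$. At the cost of one dimension, we can also remove the term of order zero.

\begin{cor}\label{cor:ucp}
Let $n\geq18$ and $0<\gamma<\Gamma$. There is a Bellman operator $G$ with constants $\gamma,\Gamma$ for which the equation $G(D^2u)=0$ has a nontrivial solution $u\in C^\infty(\R^n)$ vanishing outside a cylinder $B_R\times\R$.
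\end{cor}

To see this, take $F$ and $\varphi$ in dimension $n-1$, and set $G(M)=F(M')-\gamma M_{nn}$ and $u=e^{x_n/\sqrt\gamma}\varphi(x')$. Here a prime denotes deletion of the last coordinate.

Our second theorem concerns Pucci's operators themselves. Its conclusion is false for $\gamma=\Gamma$, by classical unique continuation.

\begin{thm}\label{thm:pucci}
There exist $n_0$ and $\ep_0>0$ with the following property. Suppose $n\geq n_0$ and $1<\Gamma/\gamma<1+\ep_0$, and fix either sign. Then there are a bounded, H\"older continuous function $V:\R^n\to\R$ and a nontrivial solution $u\in C^2(\R^n)$ of
\[
\mathcal P^\pm_{\gamma,\Gamma}(D^2u)+V(x)u=0\quad\text{in }\R^n
\]
such that $u$ vanishes on a half-space.
\end{thm}

The two theorems are proved independently, and the notation of Section~\ref{sec:bellman} is not used afterwards.

\section{A compactly supported eigenfunction}\label{sec:bellman}

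In this section we prove Theorem~\ref{thm:bellman}. The eigenfunction will have the form $e^\rho\,W\circ\iota$, where $W$ is a function on a compact manifold $X$, and $\iota$ winds a domain of $\R^n$ through $X$ ever faster as the boundary is approached. We will arrange that the direction of the Hessian determines the point of $X$. Any small error which is a smooth function on $X$ can then be absorbed into the operator.

\medskip

Put $q=n-1\geq16$ and $\T=\R/2\pi\Z$. For $y\in[-1,1]$ and $\theta\in\T^q$, define
\begin{gather*}
\ell_1=3+y,\qquad \ell_{i+1}=3^{i+1}+\ell_i\cos\theta_i,\\
x_i=\ell_i\sin\theta_i\quad(1\leq i\leq q),\qquad x_n=\ell_q\cos\theta_q.
\end{gather*}
Then $0<\ell_i<2\cdot3^i$. The pair $(\ell_q,\theta_q)$ gives the polar coordinates of $(x_n,x_q)$, and for $i<q$ the pair $(\ell_i,\theta_i)$ gives those of $(\ell_{i+1}-3^{i+1},x_i)$. Hence $(y,\theta)$ are coordinates on the closure of a smooth bounded domain $U\subseteq\R^n$, in which the Euclidean metric is $dy^2+\sum\ell_i^2d\theta_i^2$. The vector fields $e_0=Dy$ and $e_i=\ell_iD\theta_i$ are therefore orthonormal. Set
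\[
d=1-y^2,\qquad p=-\sqrt3\,y\,(1+d+\dots+d^7)^{1/2}.
\]
These functions are smooth on $\bar U$, and $3-p^2=3d^8$.

Consider the space $\bar U\times\R^q\times\T^q\times\T^q$, with points $(x,\sigma,\psi,\phi)$. For $1\leq i\leq q$, let $T_i$ be the map
\[
(\sigma_i,\psi_i,\phi_i)\mapsto(\sigma_i-1,\ \psi_i+\theta_i,\ \phi_i+2\psi_i+\theta_i),
\]
the other coordinates being fixed. It is chosen so that $(\psi_i,\phi_i)=(k\theta_i,k^2\theta_i)$ goes to $((k+1)\theta_i,(k+1)^2\theta_i)$. The maps $T_i$ generate a free and proper action of $\Z^q$. The quotient $X$ is a compact manifold with boundary, and
\[
\dim X=4q+1.
\]
Forgetting $\phi$ makes $X$ a bundle with fiber $\T^q$ over a compact manifold $B$. The transition maps are translations in $\phi$, so the derivatives $\partial_{\phi_i}$ are well defined on $X$. For $W\in C^\infty(X)$, define $HW:X\to\Sy^n$ by
\[
HW=\mathcal D_0\otimes\mathcal D_0W,\qquad \mathcal D_0=pe_0+\sum_{i=1}^qe_i\,\partial_{\phi_i}.
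\]
The operator $H$ commutes with multiplication by functions on $B$. The block of $HW$ corresponding to $e_1,\dots,e_q$ is $D^2_\phi W$, and
\begin{equation}\label{eq:trace}
\trace HW=\Delta_\phi W+p^2W.
\end{equation}

For $0<h\leq1$, set
\[
K=h^{-2}d^{-4},\qquad \rho=\int_0^yKp\,dy,\qquad s_i=(\ell_iK)^{1/2},
\]
and let $\iota:U\to X$ send $x$ to the class of $(x,s(x),0,0)$.

\begin{lem}\label{lem:wkb}
There are differential operators $H_h$ on $X$ with values in $\Sy^n$, whose coefficients are smooth on $X\times[0,1]$, such that $H_0=H$ and the following holds. For $W\in C^\infty(X)$ and $h>0$, the function $u=e^\rho\,W\circ\iota$ satisfies
\begin{equation}\label{eq:wkb}
D^2u=K^2e^\rho\,(H_hW)\circ\iota\quad\text{in }U.
\end{equation}
Moreover, $u$ extended by zero belongs to $C_c^\infty(\R^n)$.
\end{lem}

\begin{proof}
For $x\in U$ let $a_i=s_i(x)-\sigma_i$, and consider the $n$-tuple of vector fields
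\[
\mathcal V=D_x+\sum_{i=1}^q\Big(Ds_i\,\partial_{\sigma_i}+D\theta_i\,\big(a_i\partial_{\psi_i}+a_i^2\partial_{\phi_i}\big)\Big).
\]
We have $a_i\circ T_i=a_i+1$, while
\[
\mathcal V(\psi_i+\theta_i)=(a_i+1)D\theta_i,\qquad \mathcal V(\phi_i+2\psi_i+\theta_i)=(a_i+1)^2D\theta_i.
\]
Thus $\mathcal V$ is invariant under each $T_i$ and descends to the interior of $X$. Since $a_i=0$ at $(x,s(x),0,0)$, we have $D(W\circ\iota)=(\mathcal VW)\circ\iota$. Now observe that
\begin{gather*}
K^{-1}=h^2d^4,\qquad K^{-1}s_i=hd^2\ell_i^{1/2},\qquad K^{-1}s_i^2=\ell_i,\\
K^{-1}Ds_i=hd^4D\big(d^{-2}\ell_i^{1/2}\big).
\end{gather*}
All of these are smooth on $\bar U\times[0,1]$. Hence $\mathcal D_h=pe_0+K^{-1}\mathcal V$ has coefficients which are smooth on $X\times[0,1]$, and it equals $\mathcal D_0$ at $h=0$. We have $Du=Ke^\rho(\mathcal D_hW)\circ\iota$. Differentiating again gives \eqref{eq:wkb}, with $H_hW$ the symmetric part of
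\[
\big(\mathcal D_h-h^2D(d^4)\big)\otimes\mathcal D_hW.
\]
In the same way $|D^ku|\leq C_kK^ke^\rho$ for every $k$. Since $\rho\leq C-cd^{-3}$ with $c>0$, all derivatives of $u$ tend to zero at $\partial U$.
\end{proof}

Let $\Xi=\{\xi\in\Z^q:|\xi|^2=3\}$. If $b_1,\dots,b_q$ is the standard basis, then $\Xi$ consists of the vectors $\pm b_j\pm b_k\pm b_l$ with distinct indices.

\begin{lem}\label{lem:span}
The matrices $\xi\otimes\xi$, $\xi\in\Xi$, span $\Sy^q$. If $\chi$ is a nonzero homomorphism from $\Z^q$ to $\R$ or to $\T$, then those with $\chi(\xi)\neq0$ span a space of dimension at least $\binom{q-1}2$.
\end{lem}

\begin{proof}
By combining the sign choices for one triple $\{j,k,l\}$, we obtain $b_j\otimes b_k+b_k\otimes b_j$ as well as $b_j\otimes b_j+b_k\otimes b_k+b_l\otimes b_l$. These matrices span $\Sy^q$.

Suppose $2\chi(b_i)\neq0$ for some $i$, say $i=1$. For each $1<j<k$, one of the vectors $\xi=\pm b_1+b_j+b_k$ has $\chi(\xi)\neq0$. The resulting $\binom{q-1}2$ matrices are independent, as their $(j,k)$ entries show. Otherwise $\chi(b_i)=\pi$ for $i$ in a nonempty set $I$, and $\chi(b_i)=0$ for $i\notin I$. The span then contains $b_j\otimes b_k+b_k\otimes b_j$ whenever $\{j,k\}$ lies in a triple having an odd number of elements in $I$. This fails only if $I=\{j,k\}$, or if the complement of $I$ is $\{j\}$ or $\{k\}$. At most $q-1$ pairs are excluded, and $\binom q2-(q-1)=\binom{q-1}2$.
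\end{proof}

The next lemma is a version of Whitney's embedding argument.

\begin{lem}\label{lem:embed}
There exists $W\in C^\infty(X)$ such that $\Delta_\phi W=-3W$, the map $HW$ does not vanish, and $HW/|HW|$ is an embedding of $X$ into the unit sphere of $\Sy^n$.
\end{lem}

\begin{proof}
On one fiber, the solutions of $\Delta_\phi W=-3W$ are the functions $W=\operatorname{Re}\sum w_\xi e^{i\xi\cdot\phi}$, where the sum is over $\Xi/\pm$ and the $w_\xi\in\mathbb C$ are arbitrary. They satisfy
\begin{equation}\label{eq:block}
D^2_\phi W=-\sum\operatorname{Re}\big(w_\xi e^{i\xi\cdot\phi}\big)\,\xi\otimes\xi.
\end{equation}
These spaces form a vector bundle over $B$. Let $\mathcal W'$ be a finite-dimensional space of smooth sections which spans every fiber. Embed $B$ in a Euclidean space, and let $\mathcal W$ be the span of the products $fW'$, with $W'\in\mathcal W'$ and $f$ affine. We claim that almost every $W\in\mathcal W$ satisfies
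\begin{enumerate}
\item $HW(\zeta)-c\,HW(\zeta')\neq0$ for all $\zeta\neq\zeta'$ in $X$ and all $c\geq0$;
\item $\partial_v(HW)(\zeta)-c\,HW(\zeta)\neq0$ for all $\zeta\in X$, all unit vectors $v\in T_\zeta X$ (in a fixed metric), and all $c\in\R$.
\end{enumerate}
These conditions imply that $HW\neq0$ and that $HW/|HW|$ is an injective immersion, so the claim proves the lemma.

Consider any smooth family of linear maps on $\mathcal W$, depending on $k$ parameters, each of rank greater than $k$. The union of their kernels has measure zero. Indeed, locally we may select $k+1$ independent components of the maps, and their common kernels form a bundle of total dimension $\dim\mathcal W-1$. We apply this remark to the left sides of (i) and (ii), in two cases.

Suppose first that $\zeta$ and $\zeta'$ lie in different fibers, or that $v$ is not tangent to the fiber. There are at most $2\dim X+1=8q+3$ parameters. Choose an affine $f$ with $f(\zeta)=1$ and $f(\zeta')=0$ in (i), or with $f(\zeta)=0$ and $\partial_vf=1$ in (ii). For $W=fW'$, the left side is $HW'(\zeta)$. By \eqref{eq:block} and Lemma~\ref{lem:span}, the rank is at least $q(q+1)/2$. This exceeds $8q+3$, because $q\geq16$.

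Suppose next that $\zeta$ and $\zeta'$ are points $\phi\neq\phi'$ of one fiber, or that $v$ is tangent to the fiber. There are at most $5q+2$ parameters. The relevant block of the left side is given by \eqref{eq:block}, with $w_\xi$ multiplied by $1-ce^{i\xi\cdot(\phi'-\phi)}$ in (i), and by $i\xi\cdot v-c$ in (ii). This factor is nonzero if $\xi\cdot(\phi'-\phi)\neq0$ in $\T$, respectively if $\xi\cdot v\neq0$. By Lemma~\ref{lem:span}, the rank is at least $\binom{q-1}2>5q+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bellman}]
Fix $W$ as in Lemma~\ref{lem:embed}. We look for an operator which differs from the convex operator $-\trace M+\delta|M|$ by $O(\delta^2)$, where $\delta>0$ is small.

Adding $\pi$ to every $\phi_i$ changes the sign of $W$, and so leaves the smooth function $|HW|$ unchanged. The Fourier series of $|HW|$ on each fiber therefore contains only frequencies $\xi$ for which $|\xi|^2$ is even. Dividing its coefficients by the odd integers $3-|\xi|^2$, we obtain $Y\in C^\infty(X)$ with
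\[
(\Delta_\phi+3)Y=|HW|.
\]
Take $h=\delta^2$, and define
\[
W_\delta=W+\delta Y,\qquad G_\delta=H_hW_\delta,\qquad R_\delta=(3-p^2)W_\delta+\trace G_\delta-\delta|G_\delta|.
\]
As $\delta\to0$, we have $G_\delta\to HW$ in $C^\infty(X)$. By \eqref{eq:trace},
\[
R_\delta=(\Delta_\phi+3)W_\delta-\delta|HW|+O(\delta^2)=O(\delta^2)\quad\text{in }C^2(X).
\]

For small $\delta$ the map $G_\delta/|G_\delta|$ is an embedding. Smooth functions on its image extend smoothly to the sphere, with a bound on the $C^2$ norm which is uniform in $\delta$. To see this, straighten the image in finitely many charts, extend across $\partial X$, and use a partition of unity. We extend $R_\delta/|G_\delta|$ in this way, and then by homogeneity. The result is a function $g$ on $\Sy^n$, positively homogeneous of degree one and smooth away from $0$, such that
\[
g(G_\delta)=R_\delta\ \text{ on }X,\qquad |Dg|+|D^2g|\leq C\delta^2\ \text{ on }\{|M|=1\}.
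\]
Let $N(M)=\delta|M|+g(M)$. At a unit matrix $M$, the Hessian of $N$ annihilates $M$, and it is at least $\delta-C\delta^2$ on the orthogonal complement of $M$. For small $\delta$, it follows that $N$ is convex, with Lipschitz constant at most $2\delta$. Hence $N$ is the support function of a compact subset of $\{|A|\leq2\delta\}$, and
\[
F(M)=-\trace M+N(M)
\]
is a Bellman operator with constants $1-2\delta$, $1+2\delta$. By construction,
\[
F(G_\delta)=(3-p^2)W_\delta=3d^8W_\delta.
\]
Let $u=e^\rho\,W_\delta\circ\iota\in C_c^\infty(\R^n)$. According to \eqref{eq:wkb}, in $U$ we have $D^2u\neq0$ and
\[
F(D^2u)=3d^8K^2u=3h^{-4}u.
\]
The equation $F(D^2u)=3h^{-4}u$ holds trivially outside $U$. To conclude, we fix $\delta$ small, multiply $F$ by $(\gamma+\Gamma)/2$, and dilate $u$.
\end{proof}

\section{Entire solutions of Pucci's equation}\label{sec:entire}

Let $\|M\|_1$ be the sum of the absolute values of the eigenvalues of $M$. It is the maximum of $A:M$ over symmetric $A$ of operator norm at most one, and the maximum is attained at $A=\sgn M$, where $\sgn0=0$. We have $\mathcal P^-_{\gamma,\Gamma}=-\frac12(\Gamma+\gamma)\M$, where
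\[
\M(M)=\trace M+\ep\|M\|_1,\qquad \ep=\frac{\Gamma-\gamma}{\Gamma+\gamma}.
\]
We will study solutions of $\M(D^2U)=0$ which are locally close to harmonic functions $e^{-t}\Psi(x)$, with $\Delta\Psi=-\Psi$. For small $\ep$, the profile $\Psi$ evolves slowly with $t$. Our aim is to find an evolution along which the rate of decay increases.

\medskip

We begin by choosing the profiles. Throughout, $\av{\cdot}$ denotes a mean value. For $z=(z_0,\dots,z_{10})\in\R^{11}$, define the angles $\phi_0=z_0/2$ and $\phi_i=\kappa_iz_i$, $1\leq i\leq10$, where the $\kappa_i>0$ satisfy
\begin{equation}\label{eq:kappa}
\sum_{i=1}^{10}\kappa_i^2=\frac34,\qquad 1,\kappa_2^2,\dots,\kappa_{10}^2\ \text{ are linearly independent over }\mathbb Q.
\end{equation}
The functions
\[
w_1=-\cos2\phi_0,\qquad w_2=\prod_{i=0}^{10}\cos\phi_i
\]
are orthogonal solutions of $\Delta w=-w$. Let $\sigma(r)w_1+\tau(r)w_2$ be the orthogonal projection of $\|D^2(w_1+rw_2)\|_1$ onto their span.

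\begin{lem}\label{lem:profile}
There exist $\kappa_i$ satisfying \eqref{eq:kappa}, constants $\delta,\beta>0$, and $0<r_1<r_2<r_3<1$ such that, with $b(r)=\tau(r)+\delta r-r\sigma(r)$,
\begin{gather*}
b>0\ \text{ on }[r_1,r_2],\qquad b(-r_1)<0,\qquad b(r_3)<0,\\
\sigma>-\beta\ \text{ on }[-r_1,r_1],\qquad \sigma<-4\beta\ \text{ on }[r_2,r_3].
\end{gather*}
\end{lem}

\begin{proof}
Written as integrals over the angles, $\sigma$ and $\tau$ depend continuously on $r$ and the $\kappa_i$. Since the inequalities are strict, it suffices to obtain them in the limit $\kappa_2=\dots=\kappa_{10}=0$. In this limit,
\[
\sigma(r)=\av{\sigma_0(r\chi)},\qquad\tau(r)=\frac{\av{\chi\,\tau_0(r\chi)}}{\av{\chi^2}},\qquad\chi=\prod_{i=2}^{10}\cos\phi_i,
\]
where $\sigma_0$ and $\tau_0$ are the corresponding coefficients for the planar function $-\cos2\phi_0+r\cos\phi_0\cos\phi_1$. We show in Appendix~\ref{app} that, as $r\to0$,
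\begin{equation}\label{eq:expansion}
\sigma_0(r)=-\frac{2|r|}{\pi^2}+o(r),\qquad\tau_0(r)=-\frac r{2\pi}-\frac{c_0}{2\pi^2}\,r|r|+o(r^2),
\end{equation}
where $c_0=1-2^{-1/2}\log(1+\sqrt2)>0.37$. Consequently
\[
\sigma(r)=-c_1|r|+o(r),\qquad\tau(r)=-\frac r{2\pi}-c_2\,r|r|+o(r^2),
\]
with $c_1>0$. The means of $|\cos|$, $\cos^2$ and $|\cos|^3$ are $2/\pi$, $1/2$ and $4/(3\pi)$, so
\[
\frac{c_2}{c_1}=\frac{c_0}4\cdot\frac{\av{|\chi|^3}}{\av{|\chi|}\av{\chi^2}}=\frac{c_0}4\Big(\frac43\Big)^9>1.
\]
Take $r_3$ small, $r_2=r_3/4$, and $\delta=\frac1{2\pi}+\frac12(c_2-c_1)r_3$. Then
\[
b(r)=(c_2-c_1)\,r\,\big(\tfrac12r_3-|r|\big)+o(r^2),
\]
with a remainder independent of $r_3$. Hence $rb(r)>0$ for $0<|r|\leq r_2$, while $b(r_3)<0$ and $\sigma<0$ on $[r_2,r_3]$. It remains to choose $\beta$ small, and then $r_1$ small.
\end{proof}

We fix these constants. Let $m$ be a large integer, to be chosen below, and let $n=12m+1$. We write points of $\R^n$ as $(t,x)$, where
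\[
x=(y_1,\dots,y_m,z^1,\dots,z^m),\qquad y_j\in\R,\quad z^j\in\R^{11}.
\]
Let $\mathbf T$ be the torus obtained by taking every $y_j$, and every angle of every $z^j$, modulo $2\pi$. A function on $\mathbf T$ or on $\R\times\mathbf T$ is \emph{admissible} if it is even in each coordinate of $x$ and is invariant under
\begin{enumerate}
\item permutations of the $y_j$, and permutations of the $z^j$;
\item the addition of $\pi$ to any two angles of the same $z^j$.
\end{enumerate}
In what follows, $C$ may depend on $m$ but not on $\ep$, and $C_0$ depends on neither.

\begin{lem}\label{lem:E}
The space $E$ of admissible solutions of $\Delta_x\Psi=-\Psi$ on $\mathbf T$ consists of the functions
\[
\Psi(p,a,a')=\sum_{j=1}^mp\cos y_j+\sum_{j=1}^m(aw_1+a'w_2)(z^j),\qquad p,a,a'\in\R.
\]
\end{lem}

\begin{proof}
An admissible function is a sum of products of cosines, in which the eleven integer frequencies belonging to any one $z^j$ have the same parity. For such a product, let $I_*$ be the sum of the squares of the frequencies of the $y_j$. Let $I_i$ be the sum over $j$ of the squares of the frequencies of $\phi_i(z^j)$. The eigenvalue of $-\Delta_x$ is
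\[
I_*+\tfrac14I_0+\tfrac34I_1+\sum_{i=2}^{10}(I_i-I_1)\kappa_i^2.
\]
If this equals $1$, then $I_1=\dots=I_{10}\in\{0,1\}$ by \eqref{eq:kappa}. If the common value is $0$, all frequencies of the angles are even, and the product is $\cos y_j$ or $-w_1(z^j)$. If it is $1$, then for some $j$ all eleven frequencies are odd, and the product is $w_2(z^j)$.
\end{proof}

Let $k$ be one of the numbers $k_-=2\beta$ and $k_+=3\beta$. Let $Q$ be the diagonal matrix with entry $k$ at each coordinate $y_j$, entry $-\delta/\kappa_1^2$ at each coordinate $z^j_1$, and zeros elsewhere. Thus
\begin{equation}\label{eq:Q}
Q:D^2\cos y_j=-k\cos y_j,\qquad Q:D^2w_1=0,\qquad Q:D^2w_2=\delta w_2.
\end{equation}
Put $S=(I+\ep Q)^{1/2}$ and $\mathcal Hv=e^tD^2(e^{-t}v)$. The function
\begin{equation}\label{eq:U}
U=(e^{-t}v)\circ S
\end{equation}
solves $\M(D^2U)=0$ if and only if
\begin{equation}\label{eq:v}
Lv:=v_{tt}-2v_t+v+\Delta_xv=-\ep\,\mathcal N(\mathcal Hv),\qquad\mathcal N(M)=\|SMS\|_1+Q:M.
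\end{equation}
Let $P$ be the orthogonal projection onto $E$, and write $|\Psi|=\av{\Psi^2}^{1/2}$. For admissible $v$, define $\Psi_v(t)=P(v-\frac12v_t)(t)$. Then
\begin{equation}\label{eq:Psi}
\frac d{dt}\Psi_v=-\frac12PLv.
\end{equation}
Choose $\nu>0$ so that $|1-\omega|\geq3\nu$ whenever $\omega\geq0$ and $\omega^2\neq1$ is an eigenvalue of $-\Delta_x$ on $\mathbf T$. Set
\[
\|v\|_*=\sup_{l\in\Z}e^{-\nu|l|}\|v\|_{W^{2,2n}((l,l+1)\times\mathbf T)}.
\]

\begin{lem}\label{lem:center}
Let $\ep$ be small, depending on $m$. For each $\Psi\in E$, there is a unique admissible solution $v=\Phi(\Psi)$ of \eqref{eq:v} with $\|v\|_*<\infty$ and $\Psi_v(0)=\Psi$. It satisfies
\begin{equation}\label{eq:lip}
\|\Phi(\Psi)-\Phi(\tilde\Psi)-(\Psi-\tilde\Psi)\|_*\leq C\ep\,|\Psi-\tilde\Psi|.
\end{equation}
The map $\Phi$ is positively homogeneous, and $v(t_0+\cdot\,,\cdot)=\Phi(\Psi_v(t_0))$ for all $t_0$. If $\Psi$ is independent of all the $y_j$, or of all the $z^j$, then so is $v$.
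\end{lem}

\begin{proof}
We first solve $Lv=f$ with $\Psi_v(0)=0$, for admissible $f$ satisfying $\|f\|_{L^{2n}((l,l+1)\times\mathbf T)}\leq e^{\nu|l|}$ for all $l$. On the eigenspace of $-\Delta_x$ with eigenvalue $\omega^2$, we have $L=(\partial_t-1)^2-\omega^2$. If $\omega\neq1$, both roots $1\pm\omega$ have modulus at least $3\nu$. The inverse is then convolution with a kernel bounded by $Ce^{-2\nu|t|}$, uniformly in $\omega$. On $E$ we take
\[
\Psi_v(t)=-\frac12\int_0^tPf\,ds,\qquad Pv(t)=2\int_t^\infty e^{2(t-s)}\Psi_v(s)\,ds.
\]
This gives a solution $v=\mathcal Rf$ with $\|v(t)\|_{L^2(\mathbf T)}\leq Ce^{\nu|t|}$, and it is the only one with such growth. Interior $L^p$ estimates yield $\|\mathcal Rf\|_*\leq C$.

Our problem is now equivalent to $v=\Psi-\ep\,\mathcal R\mathcal N(\mathcal Hv)$. The map $v\mapsto\mathcal N(\mathcal Hv)$ preserves admissibility, and $\mathcal N$ is Lipschitz. The contraction principle gives existence, uniqueness and \eqref{eq:lip}. The iteration preserves independence of the $y_j$ or of the $z^j$. The other assertions follow from uniqueness.
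\end{proof}

The terms of $\Psi(p,a,a')$ depend on separate variables, but they are coupled through the row and column of the Hessian belonging to $t$. We now show that, for large $m$, this coupling amounts to a common growth rate. Let $\zeta$ stand for either $y_1$ or $z^1$. Accordingly, let $\Pi$ be the orthogonal projection onto the span of $\cos y_1$, or of $w_1(z^1)$ and $w_2(z^1)$.

\begin{lem}\label{lem:mean}
Let $v=\Phi(\Psi)$, $\psi=\Pi\Psi$ and $\psi_1=\Pi\Psi_v(1)$. There is $\varkappa\in[-1,1]$, the same for both choices of $\zeta$, such that
\[
\Big|\psi_1-\psi-\frac\ep2\big(\varkappa\psi+\Pi\|D^2\psi\|_1+Q:D^2\psi\big)\Big|\leq\ep\,\big(C_0m^{-1/2}+C\ep\big)\,|\psi|.
\]
\end{lem}

\begin{proof}
In this proof $\av\cdot$ is the mean over $(0,1)\times\mathbf T$, and $\av{\,\cdot\mid\zeta}$ is the mean with $\zeta$ held fixed. Let $\bar v$ be the average of $v$ with respect to $\zeta$. Let $\tilde\Psi$ be obtained from $\Psi$ by deleting the whole sum which contains $\psi$. Since $\Phi(\tilde\Psi)$ does not depend on $\zeta$, estimate \eqref{eq:lip} gives
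\begin{equation}\label{eq:vbar}
\|v-\bar v-\psi\|_*\leq C\ep|\psi|.
\end{equation}
Set $M=S(\mathcal Hv)S$ and $\bar M=S(\mathcal H\bar v)S$. Then
\[
M=\bar M+\mathcal H\psi+e,\qquad\av{\|e\|_1}\leq C\ep|\psi|.
\]
The nonzero entries of $\mathcal H\psi$ are $D^2\psi$ in the $\zeta\zeta$ block, $-D\psi$ in the $t\zeta$ and $\zeta t$ blocks, and $\psi$ in the $tt$ position. Define
\[
A=\sgn M,\qquad\bar A=\sgn\bar M,\qquad\varkappa=\av{A_{tt}},\qquad G=\|M\|_1-\|\bar M\|_1-\|D^2\psi\|_1.
\]

The rows of $\bar M$ and $\bar A$ belonging to $\zeta$ vanish, so $\bar A+\sgn D^2\psi$ has operator norm at most one. Pairing this matrix with $M$, we find $G\geq\bar A_{tt}\psi-\|e\|_1$. Since $\bar A$ is independent of $\zeta$ and $\av\psi=0$,
\begin{equation}\label{eq:lower}
\av{G-\varkappa\psi}\geq-C\ep|\psi|.
\end{equation}
On the other hand, from $\|M\|_1=A:M$ we obtain
\[
G\leq A_{tt}\psi+2|A_{t\zeta}||D\psi|+\|e\|_1.
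\]
Let $\zeta_1,\dots,\zeta_m$ be the variables which can be permuted with $\zeta=\zeta_1$. We have $\sum_j|A_{t\zeta_j}|^2\leq1$, so $\av{|A_{t\zeta}|^2}\leq1/m$ by symmetry. The functions $\av{A_{tt}\mid\zeta_j}-\varkappa$ are the projections of $A_{tt}$ onto $m$ mutually orthogonal subspaces, and they have equal norms. Since $|A_{tt}|\leq1$, each has mean square at most $1/m$. Therefore the positive part of $\av{G\mid\zeta}-\varkappa\psi$ has mean at most $(C_0m^{-1/2}+C\ep)|\psi|$. In view of \eqref{eq:lower}, a bound of the same form holds for the mean of its absolute value.

Now $\Pi\|\bar M\|_1=0$, and $\Pi$ is bounded on $L^1$ independently of $m$. Hence
\[
\Big|\int_0^1\Pi\|M\|_1\,dt-\Pi\|D^2\psi\|_1-\varkappa\psi\Big|\leq\big(C_0m^{-1/2}+C\ep\big)|\psi|.
\]
By \eqref{eq:Q} and \eqref{eq:vbar}, the integral $\int_0^1\Pi(Q:\mathcal Hv)\,dt$ differs from $Q:D^2\psi$ by at most $C\ep|\psi|$. Finally, \eqref{eq:v} and \eqref{eq:Psi} give $\psi_1-\psi=\frac\ep2\int_0^1\Pi\mathcal N(\mathcal Hv)\,dt$.
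\end{proof}

We write $\Phi_\pm$ for the map $\Phi$ corresponding to $k=k_\pm$.

\begin{prop}\label{prop:orbit}
We can fix $m$ so that the following holds for all small $\ep>0$. Let $p_0>0$, let $v=\Phi_\pm(\Psi(p_0,1,r_1))$, and write $\Psi_v(l)=\Psi(p_l,a_l,a_l')$. Then for every integer $l$ with $\pm l\geq0$, we have $p_l>0$ and
\[
\frac{|a_l|+|a_l'|}{p_l}\leq\frac C{p_0}\,e^{-\ep\beta|l|/4}.
\]
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:mean} to the translates of $v$. In one step, forward or backward, $p_l$ and the vector $(a_l,a_l')$ each undergo a relative change of at most $C\ep$. In particular $p_l>0$. Put $\varrho_l=a_l'/a_l$. We use \eqref{eq:Q} and the orthogonality of $|\cos y_1|$ to $\cos y_1$. As long as $a_l>0$ and $|\varrho_l|\leq2$, we obtain
\begin{align*}
\varrho_{l+1}-\varrho_l&=\tfrac\ep2\big(b(\varrho_l)+e_l\big),\\
\log\frac{a_{l+1}}{p_{l+1}}-\log\frac{a_l}{p_l}&=\tfrac\ep2\big(\sigma(\varrho_l)+k+e_l'\big),
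\end{align*}
where $|e_l|+|e_l'|\leq C_0m^{-1/2}+C\ep$. Note that $\varkappa$ has cancelled. We fix $m$ so large, and then take $\ep$ so small, that these errors are less than $\beta/2$, and less than half the minimum of $|b|$ on a fixed small neighborhood of $\{-r_1,r_3\}\cup[r_1,r_2]$.

Recall Lemma~\ref{lem:profile}, and that $\varrho_0=r_1$. As $l$ increases, $\varrho_l$ enters $[r_2,r_3]$ within $C/\ep$ steps and remains there. From then on, if $k=3\beta$, the quantity $\log(a_l/p_l)$ decreases by at least $\ep\beta/4$ at each step. As $l$ decreases from $0$, the number $\varrho_l$ remains in $[-r_1,r_1]$. If $k=2\beta$, then $\log(a_l/p_l)$ decreases by at least $\ep\beta/4$ at each backward step. The proposition follows.
\end{proof}

Thus the terms $\cos y_j$ dominate in the past for $k_-$, and in the future for the larger value $k_+$. Let $Z_\pm$ be the solution \eqref{eq:U} associated with $\Phi_\pm(\Psi(1,0,0))$, and let
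\[
\mu=\Big(\frac{1+\ep k_+}{1+\ep k_-}\Big)^{1/2}>1.
\]

\begin{lem}\label{lem:scale}
For small $\ep$ we have $Z_+(t,x)=c_*Z_-(\mu t,\mu x)$, where $|c_*-1|\leq C\ep$.
\end{lem}

\begin{proof}
The function $v=\Phi_-(\Psi(1,0,0))$ depends only on $(t,y)$. By Lemma~\ref{lem:center}, its $W^{2,2n}$ norm on $(l,l+1)\times\mathbf T$ is at most $Ce^{C\ep|l|}$. The solution $Z_-(\mu t,\mu x)$ has the form \eqref{eq:U} for $k=k_+$, with $\tilde v=e^{(1-\mu)t}v(\mu t,y)$ in place of $v$. Hence $\tilde v$ is an admissible solution of \eqref{eq:v} for $k_+$, and $\|\tilde v\|_*<\infty$. By \eqref{eq:lip}, $\Psi_{\tilde v}(0)=\Psi(p,0,0)$ with $|p-1|\leq C\ep$. Uniqueness gives $\tilde v=p\,\Phi_+(\Psi(1,0,0))$.
\end{proof}

\section{Failure of unique continuation for Pucci's operators}\label{sec:glue}

We now prove Theorem~\ref{thm:pucci}. We assume $\ep\leq1/2$ and use three standard facts, with constants depending only on $n$. First, the Dirichlet problem for $\M(D^2u)=0$ has a viscosity solution in any smooth bounded open set, for any continuous boundary data. Second, viscosity solutions, which include $W^{2,2n}_{\rm loc}$ strong solutions, satisfy the Evans--Krylov estimate
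\[
\|u\|_{C^{2,\alpha}(B_{1/2})}\leq C\|u\|_{L^\infty(B_1)};
\]
see \cite[Chapter 6]{CC}. Third, if $f$ and $g\geq0$ are continuous and $\M(D^2g)\geq-|f|$ in $B_1$ in the viscosity sense, then
\begin{equation}\label{eq:lmp}
g(0)\leq C\big(\|g\|_{L^1(B_1)}+\|f\|_{L^n(B_1)}\big);
\end{equation}
see \cite[Theorem 4.8]{CC}.

\begin{proof}[Proof of Theorem~\ref{thm:pucci}]
We may add variables on which nothing depends, and we may replace $u$ by $-u$. It therefore suffices to solve $\M(D^2u)=Vu$ in dimension $n_0=12m+1$, for every small $\ep>0$. Below, $j$ runs through the integers $j\geq j_0$, where $j_0$ is large. The constants $C$ do not depend on $\ep$, $j$ or $j_0$.

\medskip

\emph{Step 1: an approximate solution.} Let $v_j^\pm=\Phi_\pm(\Psi(e^{-j},1,r_1))$, and let $U_j^\pm$ be the associated solutions \eqref{eq:U}. The solution $U_0$ associated with $\Phi_\pm(\Psi(0,1,r_1))$ does not depend on $y$, and so it is the same for both signs. Let $\|\cdot\|$ denote the supremum of the $W^{2,2n}$ norms over unit balls centered in $\{|t|\leq10\}$. By \eqref{eq:lip},
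\begin{equation}\label{eq:match1}
\|U_j^\pm-U_0\|\leq Ce^{-j}.
\end{equation}
Fix an integer $J\geq8/(\ep\beta)$, and put $T_j=Jj$. Proposition~\ref{prop:orbit} and Lemma~\ref{lem:center} give
\begin{equation}\label{eq:match2}
\big\|U_j^\pm(\pm T_j+\cdot\,,\cdot)/A_j^\pm-Z_\pm\big\|\leq Ce^{-j},
\end{equation}
where $A_j^\pm=e^{\mp T_j}p_{\pm T_j}>0$, the coefficient $p_{\pm T_j}$ being that of $v_j^\pm$. Starting from $t_{j_0}=0$ and $C_{j_0}=1$, define
\[
s_j=t_j+\mu^{-j}T_j,\qquad t_{j+1}=s_j+\mu^{-j-1}T_{j+1},\qquad C_{j+1}A_{j+1}^-=c_*C_jA_j^+,
\]
and set $s_{j_0-1}=-\infty$. Since $\mu>1$, the points $t_j$ increase to a finite limit $t_*$. We call $[s_{j-1},s_j)$ the \emph{$j$th stage}. The functions
\[
u_j^\pm(t,x)=C_jU_j^\pm\big(\mu^j(t-t_j),\mu^jx\big)
\]
solve $\M(D^2u)=0$. By \eqref{eq:match1}, $u_j^-$ and $u_j^+$ agree near $t_j$ up to a relative error $Ce^{-j}$. By \eqref{eq:match2} and Lemma~\ref{lem:scale}, the same is true of $u_j^+$ and $u_{j+1}^-$ near $s_j$. Define $u_0$ on $\{t<t_*\}$ by taking $u_j^-$ on $[s_{j-1},t_j]$ and $u_j^+$ on $[t_j,s_j]$, and joining consecutive pieces with smooth cutoff functions of $t$, on intervals of length $\mu^{-j}$ about $t_j$ and $s_j$.

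The size of $u_0$ is measured by
\[
C_je^{-t'}|\Psi_{v_j^\pm}(t')|,\qquad t'=\mu^j(t-t_j),
\]
on the piece where $u_j^\pm$ is used. This quantity changes by a bounded factor over any interval of length $10\mu^{-j}$, including those containing a junction. We may thus replace it by a comparable smooth function $h(t)>0$, with $|h^{(i)}|\leq C\mu^{ij}h$ on the $j$th stage for $i\leq3$. Within a stage, the quantity decreases by a factor of at least $e^{1/2}$ when $t'$ increases by one. Hence $h\leq Ce^{-j}$ on the $j$th stage, for $j>j_0$.

For $\xi=(t,x)$ with $t$ in the $j$th stage, and any function $g$, write
\[
g_\xi(\xi')=g(\xi+\mu^{-j}\xi')/h(t),\qquad \xi'\in B_2.
\]
From \eqref{eq:lip}, \eqref{eq:match1}, \eqref{eq:match2} and the Evans--Krylov estimate, we have:
\begin{enumerate}
\item $(u_0)_\xi$ is within $Ce^{-j}$, in $W^{2,2n}(B_2)$, of a solution of $\M(D^2u)=0$, and both functions are bounded by $C$ in $C^{2,\alpha}(B_2)$;
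\item $(u_0)_\xi$ is within $C(\ep+e^{-j})$, uniformly on $B_2$, of a function $e^{-t}\Psi(x+x_0)$ with $\Psi\in E$, $C^{-1}\leq|\Psi|\leq C$ and $x_0\in\mathbf T$.
\end{enumerate}

\medskip

\emph{Step 2: correction near the nodal set.} We wish to divide the error $f=\M(D^2u_0)$ by the solution, so we must first remove it near the zeros of $u_0$. For $\eta>0$, let
\[
\mathcal O=\{(t,x):t<t_*,\ |u_0(t,x)|<\eta h(t)\}.
\]
The functions in (ii) form a compact family of nonzero analytic functions. Given $\theta>0$, we may therefore choose $\eta$, and then take $\ep$ small and $j_0$ large, so that
\begin{equation}\label{eq:narrow}
\big|\{\xi'\in B_1:\xi+\mu^{-j}\xi'\in\mathcal O\}\big|\leq\theta
\end{equation}
for every $j$ and every $\xi$ in the $j$th stage.

Let $\mathcal O'\Subset\mathcal O$ be a smooth bounded open set, and solve $\M(D^2u')=0$ in $\mathcal O'$ with $u'=u_0$ on $\partial\mathcal O'$. Let $g=|u'-u_0|$ in $\mathcal O'$, and $g=0$ elsewhere. Since $\M$ is subadditive, $\M(D^2g)\geq-|f|$ in $\{t<t_*\}$ in the viscosity sense. Let $\Theta<\infty$ be the least constant such that $g\leq\Theta e^{-j}h$ on the $j$th stage for all $j$. Applying \eqref{eq:lmp} to $g_\xi$, and using (i) and \eqref{eq:narrow}, we find
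\[
\Theta\leq C\theta\,\Theta+C.
\]
We fix $\theta=1/(2C)$, and with it $\eta$. Then $\Theta\leq2C$, independently of $\mathcal O'$. Exhausting $\mathcal O$ and using interior estimates, we obtain a solution $u_1$ of $\M(D^2u_1)=0$ in $\mathcal O$ such that
\begin{equation}\label{eq:u1}
|u_1-u_0|\leq Ce^{-j}h\quad\text{on the $j$th stage}.
\end{equation}

\medskip

\emph{Step 3: the potential.} Choose $\chi\in C_c^\infty(-\frac12,\frac12)$ with $\chi=1$ on $[-\frac14,\frac14]$, and set
\[
u=u_0+\chi\Big(\frac{u_0}{\eta h}\Big)(u_1-u_0)\quad\text{in }\{t<t_*\}.
\]
Where $|u_0|<\eta h/4$, we have $\M(D^2u)=0$, and we put $V=0$. Where $|u_0|>\eta h/8$, we have $|u|\geq\eta h/16$ by \eqref{eq:u1}, if $j_0$ is large, and we put $V=\M(D^2u)/u$. The two definitions agree on the overlap, and $\M(D^2u)=Vu$. By \eqref{eq:narrow}, the second set is not empty, so $u\not\equiv0$.

After rescaling, the support of the cutoff lies at distance at least $\eta/C$ from $\partial\mathcal O$. The Evans--Krylov estimate therefore shows that $u_\xi$ is bounded in $C^{2,\alpha}(B_1)$. By (i) and \eqref{eq:u1}, $u_\xi$ is uniformly within $Ce^{-j}$ of an exact solution obeying the same bound. By interpolation, the two are within $Ce^{-\vartheta j}$ in $C^2(B_1)$, where $\vartheta=\alpha/(2+\alpha)$. Take $\ep$ so small that $\mu^3\leq e^{\vartheta/2}$. On the $j$th stage we then have
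\[
|V|\leq C\mu^{2j}e^{-\vartheta j}\leq Ce^{-\vartheta j/2},
\]
and the $C^\alpha$ seminorm of $V$ on balls of radius $\mu^{-j}$ is at most $C\mu^{3j}$. Together these bounds imply that $V$, extended by zero for $t\geq t_*$, is bounded and H\"older continuous with exponent $\alpha/2$. Finally,
\[
|u|+|Du|+|D^2u|\leq C\mu^{2j}h\to0\quad\text{as }t\uparrow t_*.
\]
Hence $u$, extended by zero, belongs to $C^2(\R^n)$ and solves the equation everywhere.
\end{proof}

\appendix

\section{The planar expansions}\label{app}

Here we prove \eqref{eq:expansion}. Let
\[
X=-\cos2\phi_0,\quad f=\cos\phi_0,\quad g=\sin\phi_0,\quad Y=\tfrac34rf\cos\phi_1,\quad B=\tfrac{\sqrt3}4rg\sin\phi_1.
\]
With $\phi_0=z_0/2$ and $\phi_1=\sqrt3z_1/2$, we have
\[
-D^2\big(X+rf\cos\phi_1\big)=\begin{pmatrix}X+Y/3&-B\\-B&Y\end{pmatrix}.
\]
If $N$ is the norm $\|\cdot\|_1$ of this matrix, then
\[
\sigma_0(r)=2\av{NX},\qquad\tau_0(r)=4\av{Nf\cos\phi_1}.
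\]
The substitution $\phi_1\mapsto\phi_1+\pi$ shows that $\sigma_0$ is even and $\tau_0$ is odd, so we assume $r>0$.

We have $N=|X|+O(r)$ everywhere. Put $Z=B^2/X$. Where $|X|\geq Cr$, the eigenvalues of the matrix are $X+Y/3+Z$ and $Y-Z$, up to errors $O(r^3/X^2)$. There we obtain
\begin{equation}\label{eq:N}
N=|X|+\tfrac13Y\sgn X+|Z|+|Y-Z|+O(r^3/X^2).
\end{equation}
Since $\av{|X|X}=\av{YX}=0$ and $\av{|f|X}=-2/(3\pi)$, dominated convergence gives
\[
\sigma_0(r)=2\av{|Y|X}+o(r)=-\frac{2r}{\pi^2}+o(r).
\]

To compute $\tau_0$, let $G(\phi_0)$ be the mean of $Nf\cos\phi_1$ with respect to $\phi_1$. For all real $Y$ and $Z$,
\[
Y|Y-Z|=Y|Y|-|Y|Z+O(Z^2).
\]
Indeed, there is no error if $|Z|\leq|Y|$, and otherwise every term is $O(Z^2)$. Multiply \eqref{eq:N} by $f\cos\phi_1=4Y/(3r)$ and average in $\phi_1$. Using $\av{|\cos\phi_1|\sin^2\phi_1}=2/(3\pi)$, we get
\begin{equation}\label{eq:G}
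G=\frac r8f^2\sgn X-\frac{r^2}{8\pi}\frac{|f|g^2}X+O(r^3/X^2)\quad\text{where }|X|\geq Cr.
\end{equation}
We apply \eqref{eq:G} outside the intervals of radius $r^{3/4}$ about the four zeros of $X$. The error term contributes $O(r^{9/4})$ to the integral.

On one of these intervals, replace $f$ and $g$ by their values at its center. Since $G$ is also the mean of $(N-|X|)f\cos\phi_1$, this changes $G$ by $O(r^{7/4})$. The resulting expression is odd in $X$, because the substitution $(X,\phi_1)\mapsto(-X,\phi_1+\pi)$ changes the sign of the matrix. As $X$ is odd about the center, the integral of $G$ over the interval is $O(r^{5/2})$. The same bound holds for the integral of $rf^2\sgn X$. We conclude that
\[
\tau_0(r)=\frac r2\av{f^2\sgn X}-\frac{r^2}{2\pi}\,\mathrm{p.v.}\Big\langle\frac{|f|g^2}X\Big\rangle+o(r^2).
\]
From $f^2=(1-X)/2$ we find $\av{f^2\sgn X}=-1/\pi$. From $X=2g^2-1$ we find
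\[
\mathrm{p.v.}\Big\langle\frac{|f|g^2}X\Big\rangle=\frac2\pi\,\mathrm{p.v.}\!\int_0^1\frac{s^2\,ds}{2s^2-1}=\frac1\pi\Big(1-\frac{\log(1+\sqrt2)}{\sqrt2}\Big)=\frac{c_0}\pi.
\]
This establishes \eqref{eq:expansion}.

\end{document}
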